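\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\title[The error term for the average least character nonresidue]{The error term for the average least character nonresidue and shifted primes with a very large prime factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Maj}{\mathfrak{M}}
\newcommand{\Min}{\mathfrak{m}}
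\newcommand{\ba}{\mathbf{a}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\good}{\mathrm{good}}
\begin{document}

\begin{abstract}
Write $n_\chi$ for the first positive integer at which a nonprincipal Dirichlet character $\chi$ is neither $0$ nor $1$. Martin and Pollack proved that the mean of $n_\chi$ over the nonprincipal characters modulo $q$ exceeds the least prime not dividing $q$ by $O((\log\log q)^3/\log q)$. We show that the excess is at most
\[ \frac{\log\log q}{\log q}\,(\log\log\log q)^{O(1)}. \]
This is best possible apart from the exponent of $\log\log\log q$, which cannot be less than $2$. We also isolate a secondary main term, and we find the maximal order of the excess asymptotically, in terms of the least common multiple of the shifted primes $p-1$.

The main step concerns shifted primes alone. We prove that for every large $y$, there is an integer $k\le(\log y)^{O(1)}$ such that $\gg y/(k\log^2y)$ primes $p\le y$ have $(p-1)/k$ prime.
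\end{abstract}
\maketitle

\section{Introduction}

Let $\chi$ be a nonprincipal Dirichlet character modulo $q$. Its least character nonresidue $n_\chi$ is the first positive integer at which $\chi$ takes a value other than $0$ and $1$. For an individual character, the classical consequence of the generalized Riemann hypothesis is that $n_\chi\ll\log^2q$ (Ankeny \cite{An}, Bach \cite{Ba}). Typical characters behave much better, as Erd\H{o}s \cite{Er} found when he showed that the least quadratic nonresidue has a finite mean value over the primes.

Martin and Pollack \cite{MP} averaged over all the characters to one modulus. If $\ell(q)$ is the least prime not dividing $q$, then $n_\chi\ge\ell(q)$ always, and so the excess
\[ E(q)=\frac1{\phi(q)-1}\sum_{\substack{\chi\bmod q\\ \chi\ne\chi_0}}n_\chi-\ell(q) \]
is nonnegative. With $\log_j$ denoting the $j$-fold iterated logarithm, their Theorem 1.1 states that
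\[ E(q)\ll\frac{(\log_2q)^3}{\log q}. \]
(The same estimate is used in their \S3 with the exponent $2$.) Our first theorem determines the correct power of $\log_2q$, and leaves only a power of $\log_3q$ undecided.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that, for all large $q$,
\[ E(q)\le\frac{\log_2q\,(\log_3q)^{C}}{\log q}; \]
one may take $C=40000$. On the other hand, there are infinitely many $q$ with
\begin{equation}\label{eq:omega}
E(q)\gg\frac{\log_2q\,(\log_3q)^2}{\log q\,\log_4q}.
\end{equation}
\end{thm}

More can be said if we allow an arithmetic function to appear in the answer. Let $\ell'(q)$ be the second smallest prime not dividing $q$, and let $f(q)$ be the order of $\ell(q)$ modulo $q$. Put
\[ \Gamma(y)=\log\operatorname{lcm}\{p-1:p\le y\}, \]
and let $\Upsilon(s)$ be the least prime $y$ with $\Gamma(y)>s$.

\begin{thm}\label{thm:exact}
Write $s=\log_2q$, and let $C$ be as in Theorem \ref{thm:main}.
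\begin{enumerate}
\item[(a)] For large $q$, we have
$\displaystyle E(q)=\frac{\ell'(q)-\ell(q)}{f(q)}+O\bigg(\frac{s(\log s)^C}{\log^2q}\bigg)$.
\item[(b)] We have
$\displaystyle\limsup_{q\to\infty}\frac{E(q)\log q}{\Upsilon(s+s^{3/4})\log s}=1$.
\end{enumerate}
\end{thm}

Thus upper bounds for $E(q)$ amount to lower bounds for $\Gamma(y)$, and these require shifted primes with large prime factors. Martin and Pollack already used such primes. If a positive proportion of the primes $p\le y$ have a prime factor of $p-1$ exceeding $y^\theta$, then $\Gamma(y)\gg y^\theta$; for $\theta>2/3$, the argument of Section \ref{sec:excess} turns this into $E(q)\le(\log_2q)^{1/\theta+o(1)}/\log q$. Baker and Harman \cite{BH} obtained $\theta=0.677$. The Poisson--Dirichlet law for shifted primes, recently announced by OpenAI \cite{OA1}, allows any fixed $\theta<1$ and so would give the exponent $1+o(1)$. For Theorem \ref{thm:main} this is not enough: the prime factor must come within a power of $\log p$ of $p$ itself.

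\begin{thm}\label{thm:shifted}
Let $C_0=36031$. For every large $y$, there is a positive integer $k\le(\log y)^{C_0}$ such that $kr+1$ is a prime not exceeding $y$ for $\gg y/(k\log^2y)$ primes $r$.
\end{thm}

\begin{rmk}
We expect that \eqref{eq:omega} is the true maximal order of $E(q)$, but we do not prove this. Corollary \ref{cor:equiv} shows that it is equivalent to a lower bound of Hardy--Littlewood size for the prime pairs $(r,kr+1)$, summed over $k<\log y$. Our method needs larger multipliers than these. We have not tried to minimize $C$ or $C_0$.
\end{rmk}

The proof of Theorem \ref{thm:shifted} rests on a bilinear estimate, Proposition \ref{prop:II}, whose framework comes from \cite{OA1}. From that paper we take the passage to a determinant equation between lattice vectors, the padding of those vectors by small primes, the major arc kernel, and the treatment of the minor arcs after badly shaped lattices are discarded. There the multipliers exceed $\exp((\log y)^{0.1})$, and divisibility conditions are replaced by their probabilities through a long trace computation. That strategy descends from work of Tao \cite{Ta}, Helfgott and Radziwi\l\l{} \cite{HR}, and Pilatte \cite{Pi}; see also \cite{OA2}, and see \cite[\S1.2.2]{Wa} for the observation that only some of the conditions need to be replaced.

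Our contribution is a different way to make the replacement, which works for multipliers of polylogarithmic size. We randomize a single prime, and we use a friable factor to make the degree of the relevant graph far larger than the logarithm of its local size. The problem then becomes one about random submatrices, as in \cite{RV,Tr08}, and the matrix Chernoff inequality solves it. On the major arcs we follow Matom\"aki and Radziwi\l\l{} \cite{MR}, and the final sieve is a comparison argument in the manner of Harman \cite{Ha}. No result of \cite{OA1,OA2,Wa} is assumed, and we need nothing about zeros of $L$-functions beyond the classical theory.

\subsection*{Notation}
The letters $\ell$, $p$, $r$ always denote primes. The largest and smallest prime factors of $m$ are $P(m)$ and $P^-(m)$, with $P(1)=1$ and $P^-(1)=\infty$; we call $m$ \emph{$w$-friable} if $P(m)\le w$. The functions $\omega$ and $\tau$ count distinct prime factors and divisors, and $e(\theta)=e^{2\pi i\theta}$. The symbol $\|\cdot\|$ means the distance to the nearest integer for a real number, the Euclidean norm for a vector, and the operator norm for a matrix. Row and column sums of matrices are sums of absolute values. We often use Schur's test: $\|A\|^2$ is at most the largest row sum of $A$ times its largest column sum.

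\section{The excess over $\ell(q)$}\label{sec:excess}

In this section we deduce Theorems \ref{thm:main} and \ref{thm:exact} from Theorem \ref{thm:shifted}. We need the following standard upper bound sieve \cite[Theorem 2.3]{HaRi}.

\begin{prop}\label{prop:sieve}
Let $j\le3$, and let $a_i>0$ and $b_i$ be coprime integers for $1\le i\le j$. Suppose that $\mathfrak d=\prod_ia_i\prod_{i<i'}|a_ib_{i'}-a_{i'}b_i|$ is nonzero. For $y\ge2$, the number of $1\le m\le y$ for which every $a_im+b_i$ is prime is $\ll(\mathfrak d/\phi(\mathfrak d))^jy/\log^jy$.
\end{prop}

Let $T(y)$ be the number of primes $p\le y$ with $P(p-1)>y/\log y$.

\begin{lem}\label{lem:Gamma}
As $y\to\infty$, we have
\begin{equation}\label{eq:GT}
\Gamma(y)=(1+o(1))\,T(y)\log y+O\bigg(\frac{y(\log_3y)^3}{\log y}\bigg).
\end{equation}
Moreover, for large $y$ and $s$,
\begin{equation}\label{eq:sizes}
\frac{y}{(\log y)^{C_0+2}}\ll\Gamma(y)\ll\frac{y\log_2y}{\log y},
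\qquad
\frac{s\log s}{\log_2s}\ll\Upsilon(s)\ll s(\log s)^{C_0+2}.
\end{equation}
\end{lem}

\begin{proof}
No prime power dividing the least common multiple exceeds $y$, so the primes $r\le y/\log y$ contribute $O(y/\log y)$ to $\Gamma(y)$. For $r>y/\log y$, let $\nu(r)$ count the primes $p\le y$ with $r\mid p-1$. Then $\sum_r\nu(r)=T(y)$, and each $r$ with $\nu(r)>0$ contributes $\log r\sim\log y$. Applying Proposition \ref{prop:sieve} to the forms $m$, $km+1$, $k'm+1$, we find that
\begin{gather*}
T(y)\ll\sum_{k<\log y}\Big(\frac k{\phi(k)}\Big)^2\frac{y}{k\log^2y}\ll\frac{y\log_2y}{\log^2y},\\
\sum_r\binom{\nu(r)}2\ll\sum_{k<k'<\log y}\frac{y(\log_3y)^3}{k'\log^3y}\ll\frac{y(\log_3y)^3}{\log^2y}.
\end{gather*}
Since $\nu-\binom\nu2\le\min(\nu,1)\le\nu$, we obtain \eqref{eq:GT} and the upper bound for $\Gamma$. The lower bound holds because every prime $r$ counted in Theorem \ref{thm:shifted} divides the least common multiple. The bounds for $\Upsilon$ follow from $\Gamma(\Upsilon(s)-1)\le s<\Gamma(\Upsilon(s))$.
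\end{proof}

The next lemma sharpens the dichotomy used in \cite[\S2]{MP}: when nearly all small primes divide $q$, the order $f(q)$ must be large.

\begin{lem}\label{lem:order}
Suppose that $y\ge\ell(q)$ and that at most five primes $p\le y$ fail to divide $q$. Then $\Gamma(y)\le\log f(q)+O(y^{2/3}\log y)$.
\end{lem}

\begin{proof}
The primes $r\le y^{2/3}$ contribute at most $y^{2/3}\log y$ to $\Gamma(y)$. Larger primes occur at most once in the least common multiple, so those dividing $f(q)$ contribute at most $\log f(q)$. For each remaining $r$ that occurs, choose a prime $p_r\le y$ with $r\mid p_r-1$. These primes are distinct, and all but five of them divide $q$. If $p_r\mid q$, the order of $\ell(q)$ modulo $p_r$ divides $f(q)$, so it is prime to $r$ and hence less than $y^{1/3}$. The product of these $p_r$ therefore divides $\prod_{j<y^{1/3}}(\ell(q)^j-1)$. It follows that $\sum\log r\le\sum\log p_r\le(y^{2/3}+5)\log y$.
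\end{proof}

List the primes not dividing $q$ as $\ell_1<\ell_2<\cdots$, and let $H_j$ be the subgroup of $(\Z/q\Z)^\times$ generated by $\ell_1,\dots,\ell_j$.

\begin{lem}\label{lem:formula}
With $Z=\log^3q$, we have for large $q$
\[ E(q)=\sum_{j:\ \ell_j\le Z}\frac{\ell_{j+1}-\ell_j}{\#H_j}+O(q^{-1/7}). \]
Here $\ell_5\le Z$, and $\ell_{j+1}\le2Z$ in every term.
\end{lem}

\begin{proof}
The last assertions hold because $\omega(q)\ll\log q$. By multiplicativity, $n_\chi$ is one of the $\ell_j$, and $n_\chi>\ell_j$ exactly when $\chi$ is trivial on $H_j$. Hence
\[ E(q)=\sum_{j\ge1}(\ell_{j+1}-\ell_j)\frac{\phi(q)/\#H_j-1}{\phi(q)-1}. \]
The fraction is at most $1/\#H_j$ and differs from it by $O(1/\phi(q))$. So it remains to bound the terms with $\ell_j>Z$.

For these $j$, the group $H_j$ contains every product of $u=\lfloor\log q/\log Z\rfloor$ distinct primes $\ell_i\le Z$. These products are distinct integers in $[1,q]$, so
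\[ \#H_j\ge\bigg(\frac{\pi(Z)-\omega(q)}u\bigg)^u=q^{2/3+o(1)}. \]
For $t<n_\chi$ we have $\sum_{m\le t}\chi(m)=t\phi(q)/q+O(2^{\omega(q)})$, and so $n_\chi\le q^{1/2+o(1)}$ by the P\'olya--Vinogradov inequality. Thus every nonzero term has $\ell_{j+1}\le q^{1/2+o(1)}$, and the terms with $\ell_j>Z$ total at most $q^{-1/6+o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}\textup{(a)}]
The term $j=1$ in Lemma \ref{lem:formula} is the claimed main term. If $f(q)\ge\log^5q$, the whole sum is at most $2Z/f(q)\le2/\log^2q$. Otherwise, Lemma \ref{lem:order} with $y=\ell_5$ and \eqref{eq:sizes} give
\begin{equation}\label{eq:l5}
\ell_5\ll s(\log s)^{C_0+2}.
\end{equation}
The products $\ell_1^{a_1}\cdots\ell_j^{a_j}$ with $0\le a_i\le\log q/(5\log\ell_5)$ then show that $\#H_j\gg(\log q/\log s)^j$ for $j\le5$. So the terms with $2\le j\le4$ contribute $O(\ell_5\log^2s/\log^2q)$, and those with $j\ge5$ contribute $O(Z\log^5s/\log^5q)$. Both are $O(s(\log s)^{C_0+4}/\log^2q)$.
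\end{proof}

We now construct moduli for which the secondary term is large.

\begin{lem}\label{lem:construct}
For each large real $t$, there is a modulus $q$ with $\log_2q=t+O(\log_2t)$ and
\[ E(q)\ge(1+o(1))\frac{\Upsilon(t)\log t}{\log q}. \]
\end{lem}

\begin{proof}
Let $y=\Upsilon(t)$, so that $\log y\sim\log t$, and choose a prime $\ell$ between $y/\log y$ and $2y/\log y$. The least common multiple of the numbers $p-1$ with $p<y$ is at most $e^t$, so it has a multiple $g\in[e^t,2e^t]$. Let $q$ be the largest divisor of $\ell^g-1$ that is coprime to the prime $y$. In terms of the $y$-adic valuation,
\[ v_y(\ell^g-1)\le v_y(\ell^{(y-1)g}-1)=v_y(\ell^{y-1}-1)+v_y(g), \]
so the factor removed is at most $\ell^yg$. Hence $\log q\sim g\log\ell\sim g\log t$. By Fermat's theorem, every prime $p<y$ other than $\ell$ divides $q$. Therefore $\ell(q)=\ell$, $\ell'(q)=y$, and $f(q)\le g$. The lemma now follows from Theorem \ref{thm:exact}(a).
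\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}\textup{(b)}]
If $f(q)\ge\log^5q$, we saw that $E(q)\ll1/\log^2q$. If $s\log q\le f(q)<\log^5q$, then part (a) and \eqref{eq:l5} give $E(q)\log q\ll(\log s)^{C_0+2}$, which is also negligible. Suppose that $f(q)<s\log q$. By \eqref{eq:l5} and Lemma \ref{lem:order},
\[ \Gamma(\ell_2)\le s+\log s+s^{2/3+o(1)}\le s+s^{3/4}, \]
and so $\ell_2<\Upsilon(s+s^{3/4})$. Also $\ell_1^{f(q)}>q$, whence $1/f(q)\le(1+o(1))\log s/\log q$. By part (a), the upper limit is at most $1$.

For the reverse inequality, the moduli of Lemma \ref{lem:construct} satisfy $s+s^{3/4}\le t+2t^{3/4}$. So it is enough to know that $\Upsilon(t+2t^{3/4})/\Upsilon(t)$ has lower limit $1$. If this ratio exceeded $1+\delta$ for all large $t$, iteration would give $\log\Upsilon(2t)\gg_\delta t^{1/4}$, contrary to \eqref{eq:sizes}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
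Insert the upper bound for $\Upsilon$ from \eqref{eq:sizes} into Theorem \ref{thm:exact}(b), and the lower bound into Lemma \ref{lem:construct}.
\end{proof}

The same results describe exactly what is needed to close the remaining gap.

\begin{cor}\label{cor:equiv}
The bound $E(q)\ll\log_2q\,(\log_3q)^2/(\log q\log_4q)$ holds for all large $q$ if and only if $T(y)\gg y\log_2y/\log^2y$ for all large $y$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:exact}(b) and Lemma \ref{lem:construct}, the first statement is equivalent to $\Upsilon(t)\ll t\log t/\log_2t$, and hence to $\Gamma(y)\gg y\log_2y/\log y$. Now apply \eqref{eq:GT}.
\end{proof}

\section{A bilinear form averaged over small multipliers}\label{sec:II}

From now on $x$ is large and $L=\log x$. Besides textbook facts about exponential sums and Dirichlet polynomials, this section uses two results from the literature. The first is the matrix Chernoff inequality.

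\begin{prop}\label{prop:chernoff}
Let $Z_1,\dots,Z_j$ be independent random positive semidefinite $\nu\times\nu$ matrices, with $\|Z_i\|\le b$ and $\|\sum\mathbb EZ_i\|\le\mu$. For $\lambda>0$, the probability that $\|\sum Z_i\|>9\mu+\lambda b$ is at most $\nu e^{-\lambda}$.
\end{prop}

Indeed, \cite[Theorem 1.1]{Tr12} bounds the probability that the norm is at least $t$ by $\nu(e\mu/t)^{t/b}$ when $t\ge\mu$. The second result is the usual consequence of the Vinogradov--Korobov zero-free region for Dirichlet $L$-functions (see \cite[Chapter 9]{Mo}) together with Siegel's theorem.

\begin{prop}\label{prop:VK}
Fix $A>0$. Uniformly for $\exp(L^{4/5})\le N\le x$, $c\le L^A$, $b\in\Z$, and $|t|\le x^2$,
\[ \sum_{\substack{N<p\le2N\\p\equiv b\bmod c}}p^{it}\ll_A\frac N{1+|t|}+\frac N{L^A}. \]
\end{prop}

Fix the parameters
\[ w=\lfloor L^{1/10}\rfloor,\quad G=L^{10},\quad Y=L^{30},\quad W=Y^4,\quad z=W^{300},\quad K=Yz=L^{36030}. \]
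Let $\cD$ be the set of $w$-friable integers in $(Y,2Y]$, and let $\cP$ be the set of primes in $(z,2z]$. Our multipliers form the set
\[ \cK=\{dp:d\in\cD,\ p\in\cP\}\subset(K,4K]. \]
Each has only one such factorization. Dickman's theorem gives $\#\cD\gg Y$, and so $\#\cK\gg K/\log L$.

\begin{prop}\label{prop:II}
Let $N$ be an integer with $\exp(L^{4/5})\le N\le x^{1/2}\exp(-L^{4/5})$, let $\cN$ be the set of primes in $(N,2N]$, and put $M=x/N$. Let $\alpha_m\in[-1,1]$ be supported on $(M,17M]$, and suppose that
\begin{equation}\label{eq:SW}
\sum_{\substack{m\le t\\m\equiv b\bmod c}}\alpha_m\ll\frac M{z^2}\qquad\text{for all $t$, all $b$, and all $c\le z$.}
\end{equation}
Put $g(v)=\sum_{mn=v,\,n\in\cN}\alpha_m$. Then
\begin{equation}\label{eq:II}
\sum_{h\ge1}\bigg(\sum_{k\in\cK}g(kh+1)\bigg)^2\ll xKL^{-8}.
\end{equation}
\end{prop}

We keep these hypotheses for the rest of the section, with $n,n'$ denoting elements of $\cN$. Note that $g(v)\ll L$, that $g$ is supported on $(x,34x]$, and that $M/N\ge\exp(2L^{4/5})$.

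Call $(d,d')\in\cD^2$ \emph{admissible} if $\gcd(d,d')\le G$. For such a pair, and for triples $\ba=(a,n,p)$ and $\ba'=(a',n',p')$ in $\Z\times\cN\times\cP$, put $\Delta=dan'-d'a'n$ and consider the conditions
\begin{gather}
an'\equiv p\pmod{d'},\qquad a'n\equiv p'\pmod d,\label{eq:cong}\\
\Delta=dp-d'p'.\label{eq:det}
\end{gather}
Let $\kappa^{\ne}_{d,d'}(\ba,\ba')$ be $1$ if \eqref{eq:cong} and \eqref{eq:det} hold and $p\ne p'$, and $0$ otherwise. Define $\kappa^=_{d,d'}$ in the same way with $p=p'$.

We detect \eqref{eq:det} by the circle method. Let $\Maj$ be the set of $\theta\in\R/\Z$ with $\|c\theta\|\le2W^2/K$ for some positive integer $c\le W$, and let $\Min$ be its complement. The measure of $\Maj$ is at most $4W^3/K$. Fix an even smooth function $\Phi\colon\R\to[0,1]$ that equals $1$ on $[-3,3]$ and vanishes outside $[-4,4]$. When \eqref{eq:cong} holds, put
\[ \kappa^{\Maj}_{d,d'}(\ba,\ba')=\Phi(\Delta/K)\int_{\Maj}e\big(\theta(\Delta-dp+d'p')\big)\,d\theta, \]
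and otherwise let this be $0$. Define $\kappa^{\Min}_{d,d'}$ similarly. All four kernels are real, and
\begin{equation}\label{eq:kernels}
\kappa^{\ne}_{d,d'}+\kappa^{=}_{d,d'}=\kappa^{\Maj}_{d,d'}+\kappa^{\Min}_{d,d'}.
\end{equation}

Call the pair $(a,n)$, and any triple $(a,n,p)$, \emph{bad} if there are integers $c,s$ with
\begin{equation}\label{eq:bad}
ac\equiv s\pmod n,\qquad0<|c|\le NW/z,\qquad|s|\le W,
\end{equation}
and \emph{good} otherwise. A good pair has $n\nmid a$. Finally, put $\beta(\ba)=\alpha_{a/p}$ if $p\mid a$, and $\beta(\ba)=0$ otherwise. For any of the four kernels, let
\[ S^\bullet=\sum_{(d,d')\text{ admissible}}\ \sum_{\ba,\ba'}\beta(\ba)\beta(\ba')\kappa^\bullet_{d,d'}(\ba,\ba'), \]
and let $S^\bullet_\good$ be the same sum with both triples required to be good.

\begin{lem}\label{lem:reduce}
The left side of \eqref{eq:II} equals $S^{\Maj}+(S^{\ne}_\good-S^{\Maj}_\good)+O(xKL^{-8})$.
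\end{lem}

\begin{proof}
Expand the square as a sum over $k=dp$ and $k'=d'p'$. There are $O(K^2/G)$ pairs with $p=p'$ or $\gcd(d,d')>G$, and each contributes $O(xL^2/K)$. For any other pair, we are summing $\alpha_m\alpha_{m'}$ over the solutions of
\[ mn'=k'h+1,\qquad m'n=kh+1. \]
These equations imply \eqref{eq:cong} and \eqref{eq:det} with $a=pm$ and $a'=p'm'$. Conversely, \eqref{eq:det} reads $k(mn'-1)=k'(m'n-1)$, so that $p'\mid mn'-1$, while \eqref{eq:cong} gives $d'\mid mn'-1$. This recovers $h$. So the left side of \eqref{eq:II} is $S^{\ne}+O(xKL^{-8})$.

It remains to bound the contribution of bad triples to $S^{\ne}$ and $S^{\Maj}$. Fix $k$, $k'$, and $\Delta$ with $0<|\Delta|\le4K$, and count the solutions of $kmn'-k'm'n=\Delta$ with $(pm,n)$ bad; the case of $(p'm',n')$ is symmetric. From \eqref{eq:bad} we get $dsn'\equiv c\Delta\not\equiv0\pmod n$. Hence, given $n$, each of the $O(NW^2/z)$ pairs $(c,s)$ allows at most one $n'$. Also $n\ne n'$, since $n\nmid\Delta$. Given $n$ and $n'$, the integer $m$ therefore lies in one class modulo $k'n/\gcd(k,k')$, and it determines $m'$. The number of solutions is thus
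\[ \ll N\cdot\frac{NW^2}z\cdot\frac{M\gcd(k,k')}{KN}=\frac{xW^2\gcd(k,k')}{zK}. \]
When $\Delta=0$, there are $O(xL^2\gcd(k,k')/K)$ solutions in all, because $k'/\gcd(k,k')$ divides $mn'$. Now $\sum_{k,k'\le4K}\gcd(k,k')\ll K^2L$ and $\kappa^{\Maj}_{d,d'}\ll W^3/K$. So bad triples contribute $O(xKL^3W^5/z)$ to either sum, which is acceptable.
\end{proof}

We turn first to $S^{\Maj}$, where the cancellation comes from Dirichlet polynomials.

\begin{lem}\label{lem:DP}
Let $c\le z$, let $b_1,b_2\in\Z$, and let $|\epsilon_p|\le1$. Put $F=F_1F_2F_3$, where
\[ F_1(t)=\sum_{p\in\cP}\epsilon_pp^{it},\qquad F_2(t)=\sum_{m\equiv b_1\bmod c}\alpha_mm^{it},\qquad F_3(t)=\sum_{\substack{n\in\cN\\n\equiv b_2\bmod c}}n^{it}. \]
For every interval $I\subset[-x^2,x^2]$ of length $x$, we have $\int_I|F(t)|^2\,dt\ll x^2z^{2-1/15}L^2$.
\end{lem}

\begin{proof}
The mean value theorem \cite[Theorem 9.1]{IK} gives $\int_I|F_2F_3|^2\ll x^2L^2$, which handles the $t$ with $|F_1(t)|<z^{29/30}$. For $|t|<z$, partial summation and \eqref{eq:SW} give $F_2(t)\ll M/z$, so these $t$ contribute $O(x^2z)$.

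For the remaining $t$ we have $F_1F_3\ll N$ by Proposition \ref{prop:VK}. Their contribution is therefore $\ll N^2\sum_{t\in\cT}|F_2(t)|^2$ for some $1$-spaced set $\cT\subset I$ on which $|F_1|\ge z^{29/30}$. Let $j=\lceil L/\log z\rceil$. The discrete mean value theorem \cite[Theorem 9.4]{IK}, applied to $F_1^j$, gives
\[ \#\cT\cdot z^{29j/15}\ll L(2z)^j\,j!\,z^j. \]
Since $2j\le L=z^{1/36000}$ and $z^j\le xz$, it follows that $\#\cT\le x^{1/13}$. The exponent pair $(\frac16,\frac23)$ (see \cite{GK}) gives
\[ \sum_{M<m\le17M}m^{it}\ll\frac M{1+|t|}+M^{1/2}|t|^{1/6}. \]
Applying Schur's test to the Gram matrix of the vectors $(m^{it})_m$, for $t\in\cT$, we get
\[ \sum_{t\in\cT}|F_2(t)|^2\ll M\big(ML+x^{1/13}M^{1/2}x^{1/6}\big)\ll M^2L, \]
because $M\ge x^{1/2}$. So the remaining $t$ contribute $O(x^2L)$.
\end{proof}

\begin{lem}\label{lem:major}
We have $S^{\Maj}\ll xKL^2/W$.
\end{lem}

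\begin{proof}
Fix $(d,d')$ and $\theta=b/c_0+\eta\in\Maj$, where $c_0\le W$ and $|\eta|\le2W^2/K$. Write $a=pm$ and $a'=p'm'$, and split $p,m,n,p',m',n'$ into classes modulo $c=c_0dd'\le W^2$. In each of the at most $W^{12}$ cases, both $e(b\Delta/c_0)$ and the truth of \eqref{eq:cong} are fixed. We are left with sums
\begin{equation}\label{eq:majsum}
\sum\alpha_m\alpha_{m'}\,e(-\theta dp)\,e(\theta d'p')\,\Phi\Big(\frac{v-v'}K\Big)e\big(\eta(v-v')\big),
\end{equation}
where $v=dpmn'$ and $v'=d'p'm'n$ lie in $(Kx,136Kx]$.

Put $u_1=\log(v'/Kx)\in(0,5)$ and $u_2=x\log(v/v')$. Then $(v-v')/K$ equals $\rho=xe^{u_1}(e^{u_2/x}-1)$, and the last two factors in \eqref{eq:majsum} have product
\[ \Psi(u_1,u_2)=\Phi(u_1/2)\,\Phi(\rho)\,e(\eta K\rho). \]
As a function on $\R^2$, $\Psi$ is supported in a fixed box, and its derivatives of order $j$ are $O_j(W^{2j})$. Hence $\Psi=\iint\widehat\Psi(\xi,\zeta)e^{i(\xi u_1+\zeta u_2)}\,d\xi\,d\zeta$, where
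\[ \widehat\Psi(\xi,\zeta)\ll_A\big(1+(|\xi|+|\zeta|)/W^2\big)^{-A}. \]
This separates the variables, and \eqref{eq:majsum} is at most
\[ \iint|\widehat\Psi(\xi,\zeta)|\,|F(\zeta x)|\,|\widetilde F(\xi-\zeta x)|\,d\xi\,d\zeta \]
in absolute value, where $F$ and $\widetilde F$ are as in Lemma \ref{lem:DP}. The region $|\xi|+|\zeta|>x^{1/2}$ is negligible. Elsewhere we apply Cauchy's inequality and Lemma \ref{lem:DP} on each unit interval of $\zeta$, which bounds the integral by $O(W^4xz^{2-1/15}L^2)$. Altogether,
\[ S^{\Maj}\ll Y^2\cdot\frac{W^3}K\cdot W^{12}\cdot W^4xz^{2-1/15}L^2=\frac{xKL^2}W.\qedhere \]
\end{proof}

To compare $S^{\ne}_\good$ with $S^{\Maj}_\good$, we treat all pairs $(d,d')$ in a single matrix. Put
\[ Q_0=\prod_{\ell\le w}\ell^{\,w^2},\qquad Q=\prod_{\ell\le w}\ell^{\,w^2+w}. \]
Every $d\in\cD$ divides $Q/Q_0$, and $\tau(Q)\le(1+1/w)^w\tau(Q_0)\le3\tau(Q_0)$. The number $Q$ exceeds any fixed power of $L$, while $\log Q\ll L^{3/10}$.

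A \emph{vertex} is a pair $\bv=(J,\ba)$ with $J\mid Q$ and $\ba$ good. For each of the four kernels, define
\[ A^\bullet(\bv,\bv')=\sum\kappa^\bullet_{d,d'}(\ba,\ba'), \]
summed over the admissible $(d,d')$ for which $J/d=J'/d'$ is a divisor of $Q_0$. The ratio $d/d'$ is fixed in this sum, so there are at most $G$ terms. These matrices are real and symmetric. By \eqref{eq:kernels}, we may put
\[ A=A^{\ne}-A^{\Maj}=A^{\Min}-A^{=}. \]
The \emph{class} of a vertex $(J,a,n,p)$ is the pair $(p,b\bmod p)$ determined by
\[ a+bQ^2n/J\equiv0\pmod p. \]
Equivalently, the class records $p$ and the residue of $Ja/n$ modulo $p$. Let $\Pi_{p,b}$ be the coordinate projection onto this class. The next two lemmas bound $A$ on single classes and then globally.

\begin{lem}\label{lem:local}
Every row sum of $A$ is at most $z^2$. For any class projections $\Pi$ and $\Pi'$, we have $\|A\Pi\|\ll(KG)^{1/2}$ and $\|\Pi'A\Pi\|\ll G$.
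\end{lem}

\begin{proof}
Fix a row $(J,a,n,p)$. We claim that:
\begin{enumerate}
\item[(i)] in $A^{\ne}$, its sum over the columns of any one class is at most $G$;
\item[(ii)] in $A^{\ne}$, its full sum is $O(K)$;
\item[(iii)] in $A^{\Maj}$, its sum over the columns of any one class is $O(YW^3/z)$.
\end{enumerate}
There are $O(z^2)$ classes, so (iii) bounds the full row sums of $A^{\Maj}$ by $O(zYW^3)$. The lemma then follows from symmetry and Schur's test, applied to $A^{\ne}$ and $A^{\Maj}$ separately.

For a nonzero entry of $A^{\ne}$, equation \eqref{eq:det} gives the two congruences
\begin{equation}\label{eq:two}
\frac{J'a'}{n'}\equiv\frac{Ja}n-\frac{Jp}{nn'}\pmod{p'},\qquad d(an'-p)\equiv-d'p'\pmod n.
\end{equation}
Suppose that two such entries have columns in the same class, and use subscripts $1$ and $2$ for their data. Since $p'\ne p$, the first congruence shows that $n_1'-n_2'=p'c$ for an integer $c$, with $|c|\le N/z$. The second then gives
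\[ a\cdot d_1d_2c\equiv d_1d_2'-d_2d_1'\pmod n. \]
As $4Y^2\le W$ and $(a,n)$ is good, we must have $c=0$, and then $d_1d_2'=d_2d_1'$. So $n_1'=n_2'$ and $J_1'=J_2'$, and \eqref{eq:det} gives $a_1'=a_2'$. Each class therefore contains at most one nonzero entry of the row, which proves (i).

For (ii), fix $(d,d')$. The column is determined by the point $(n',p')$, which lies in an $N\times z$ rectangle. Suppose that $\nu\ge1$ such points occur. Then \eqref{eq:cong} forces $\gcd(a,d')=1$, and by \eqref{eq:cong} and \eqref{eq:two} the differences of the points lie in the lattice
\[ \{(c,s)\in\Z^2:d'\mid c,\ \ dac\equiv-d's\bmod n\}, \]
which has index $d'n$. If the points are not collinear, triangulating their convex hull gives $(\nu-2)d'n/2\le Nz$. If they are collinear and $\nu>1+z/Y$, then two of them differ by a nonzero $(c,s)$ with $|c|\le NY/z$ and $|s|\le Y$. Here $c\ne0$, since otherwise $n\mid s$. But then $(dc,-d's)$ satisfies \eqref{eq:bad}, a contradiction. So $\nu\ll z/Y$ in both cases, and summing over $(d,d')$ proves (ii).

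For (iii), again fix $(d,d')$, and with it $J'$. The condition $|\Delta|\le4K$ confines the reduced fraction $a'/n'$ to an interval of length $8z/N^2$. Two columns in one class satisfy $a_1'n_2'\equiv a_2'n_1'\pmod{p'}$, so their fractions differ by at least $z/(4N^2)$. Hence there are $O(1)$ columns, each with $\kappa^{\Maj}_{d,d'}\ll W^3/K$. Summing over $(d,d')$ proves (iii).
\end{proof}

\begin{lem}\label{lem:global}
We have $\|A\|\ll zL$.
\end{lem}

\begin{proof}
Given a row of $A^=$ and a pair $(d,d')$, equation \eqref{eq:det} determines $n'$ modulo $n$, and so it determines the column. Hence $\|A^=\|\ll Y^2$.

The part of $A^{\Min}$ belonging to $(d,d')$ is a direct sum, over the divisors of $Q_0$, of copies of the matrix $\kappa^{\Min}_{d,d'}$ on good triples. Split the rows of that matrix according to $n\bmod d$, and the columns according to $n'\bmod d'$. This costs a factor $(dd')^{1/2}\le2Y$ in the norm, and within each block the conditions \eqref{eq:cong} merely delete some rows and columns. By Parseval's identity in the variables $p$ and $p'$, each block has norm at most $\sup_{\theta\in\Min}\|B_\theta\|$. Here $B_\theta$ is the matrix indexed by good pairs $(a,n)$ and $(a',n')$, with entries $\Phi(\Delta/K)e(\theta\Delta)$. We will show that
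\begin{equation}\label{eq:Btheta}
\|B_\theta\|\ll KL/W\qquad(\theta\in\Min).
\end{equation}
This gives $\|A^{\Min}\|\ll Y^3KL/W=zL$, as required.

Identify the rows and columns with the vectors $(da,n)$ and $(d'a',n')$, whose determinant is $\Delta$. Group the rows by placing $da/n$ in intervals of length $K/N^2$. A column has nonzero entries in only $O(1)$ groups, so it suffices to treat one group together with its nonzero columns. Fix a row $(da_0,n_0)$ in the group, and give $\R^2$ the norm
\[ |(b,c)|_*=\max\big(|da_0c-n_0b|/K,\ |c|/N\big). \]
All the rows and columns in question have norm $O(1)$, and the unit ball has area $\asymp K$. By Minkowski's second theorem, $\Z^2$ has a basis whose norms $\lambda_1\le\lambda_2$ satisfy $\lambda_1\lambda_2\asymp1/K$. In this basis, vectors of norm $O(1)$ have coordinates $|x_i|\le X_i$, where $X_i\asymp1/\lambda_i$.

We have $\lambda_1>W/(2K)$. For otherwise the first basis vector $(b,c)$ would satisfy $|da_0c-n_0b|\le W$ and $|dc|\le NW/z$, with $c\ne0$ because $n_0>W$, and $(a_0,n_0)$ would be bad. Therefore
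\[ X_1X_2\asymp K,\qquad W\ll X_2\ll X_1\ll K/W. \]

In the new coordinates, $\Delta=\pm(x_1x_2'-x_2x_1')$. So for real $\vartheta$, the matrix $(e(\vartheta\Delta))$ is a submatrix of $\Omega\otimes\Omega^*$, where $\Omega=(e(\pm\vartheta x_1x_2))_{|x_1|\le X_1,\,|x_2|\le X_2}$. Its norm is at most
\begin{equation}\label{eq:Omega}
\|\Omega^*\Omega\|\ll\sum_{|j|\le2X_2}\min\big(X_1,\|j\vartheta\|^{-1}\big),
\end{equation}
which is always $O(K)$. Now let $\vartheta=\theta+\eta/K$ with $\theta\in\Min$ and $|\eta|\le W$. Then $\|c\vartheta\|>W/K$ for all $c\le W$. So Dirichlet's theorem provides a reduced fraction $b/c$ with $W<c\le K/W$ and $|\vartheta-b/c|\le c^{-2}$, and \eqref{eq:Omega} is
\[ \ll(X_2/c+1)(X_1+c\log c)\ll KL/W. \]
Finally, $\Phi(\Delta/K)=\int\widehat\Phi(\eta)e(\eta\Delta/K)\,d\eta$, and $\int_{|\eta|>W}|\widehat\Phi|\ll1/W$. This proves \eqref{eq:Btheta}.
\end{proof}

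Lemma \ref{lem:global} ignores the fact that $\beta$ is supported on triples with $p\mid a$, a condition of density about $1/z$. We recover this factor by showing that the condition acts like a random choice of one class for each $p$. For an integer $u$, put $X(u)=\sum_{p\in\cP}\Pi_{p,u}$.

\begin{lem}\label{lem:random}
Let $\cW$ be a set of at most $Q^4$ vertices, and let $A_\cW$ be the corresponding principal submatrix of $A$. Among any $U\ge\exp(L^{4/5})$ consecutive integers $u$, at most $UQ^{-5}$ satisfy $\|X(u)A_\cW X(u)\|>18L^{21}$.
\end{lem}

\begin{proof}
Restrict all matrices to $\cW$ and write $A$ for $A_\cW$; the bounds of Lemmas \ref{lem:local} and \ref{lem:global} persist. Let $\sigma_1=\max\|A\Pi\|$ and $\sigma_2=\max\|\Pi'A\Pi\|$, the maxima being over class projections.

First choose the residues $u_p\bmod p$ independently and uniformly. Put $X_p=\Pi_{p,u_p}$, and $X_\cS=\sum_{p\in\cS}X_p$ for $\cS\subset\cP$. For a fixed matrix $B$ on $\cW$, we have $\|BX_\cS\|^2=\|\sum_{p\in\cS}BX_pB^*\|$, and the expectation of this sum has norm at most $\|B\|^2/z$. By Proposition \ref{prop:chernoff},
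\begin{equation}\label{eq:onestep}
\|BX_\cS\|\le3z^{-1/2}\|B\|+L^{1/2}\max_\Pi\|B\Pi\|
\end{equation}
except with probability at most $Q^4e^{-L}$.

Apply \eqref{eq:onestep} to $B=A$, and to $B=\Pi A$ for each nonempty class. Then condition on $X_\cS$, and apply it to $B=X_\cS A$ with the complementary set $\cS^c$. Except with probability at most $3Q^8e^{-L}$, we obtain
\begin{align*}
\|X_\cS AX_{\cS^c}\|&\le3z^{-1/2}\|AX_\cS\|+L^{1/2}\max_\Pi\|\Pi AX_\cS\|\\
&\le9\|A\|/z+6(L/z)^{1/2}\sigma_1+L\sigma_2.
\end{align*}
This is $O(L+(LYG)^{1/2}+LG)$, and so it is at most $\Theta=L^{21}$. Let $R=\lceil L^{1/2}\rceil$. Since $\|A\|\le z^2$,
\[ \mathbb E\|X_\cS AX_{\cS^c}\|^{2R}\le\Theta^{2R}+3Q^8e^{-L}z^{4R}\le(2\Theta)^{2R}. \]
Now use the identity
\[ X_\cP AX_\cP=\sum_{p\in\cP}X_pAX_p+4\cdot2^{-\#\cP}\sum_{\cS\subset\cP}X_\cS AX_{\cS^c}. \]
The first sum is block diagonal, of norm at most $\sigma_2\le\Theta$. Minkowski's inequality gives $\mathbb E\|X_\cP AX_\cP\|^{2R}\le(9\Theta)^{2R}$, and therefore
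\begin{equation}\label{eq:trace}
\mathbb E\operatorname{tr}(X_\cP AX_\cP)^{2R}\le Q^4(9\Theta)^{2R}.
\end{equation}

Expand this trace as a sum over closed walks of length $2R$ in $\cW$. A walk is counted when each of its vertices lies in a chosen class. For $X(u)$, this either never happens or places $u$ in a single residue class modulo the product of the primes involved. So the proportion of our $U$ integers for which a walk is counted differs by at most $1/U$ from its probability in the independent model. The absolute weights of all the walks total at most $Q^4z^{4R}\le U$. Hence the average of $\operatorname{tr}(X(u)AX(u))^{2R}$ exceeds the right side of \eqref{eq:trace} by at most $1$. By Markov's inequality, the proportion of $u$ for which the norm exceeds $18\Theta$ is at most $2Q^44^{-R}\le Q^{-5}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:II}]
Regard $\beta$ as a function on the vertices that does not depend on $J$. Then
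\begin{equation}\label{eq:form}
\langle\beta,A\beta\rangle=\tau(Q_0)\big(S^{\ne}_\good-S^{\Maj}_\good\big),\qquad\|\beta\|^2\ll\tau(Q_0)zx.
\end{equation}
Call $Ja/n$ the \emph{position} of a vertex. If $A(\bv,\bv')\ne0$, the two positions differ by at most $4KQ_0/N^2\le Q^2/N^2$. For $i\in\Z$, let $\cV_i$ be the set of vertices with position in $[iQ^2/N^2,(i+1)Q^2/N^2)$, and put $\cW_i=\cV_{i-1}\cup\cV_i\cup\cV_{i+1}$. Distinct good pairs give fractions $a/n$ at least $1/(4N^2)$ apart, so
\[ \#\cW_i\le\tau(Q)z(12Q^2+1)\le Q^4. \]
Let $\mu_i$ be the norm of the principal submatrix of $A$ on those vertices of $\cW_i$ that have $p\mid a$. Sorting the rows by the set $\cV_i$ containing them, we get
\begin{equation}\label{eq:blocks}
|\langle\beta,A\beta\rangle|\le\sum_i\mu_i\sum_{\bv\in\cW_i}\beta(\bv)^2.
\end{equation}
The positions in the support of $\beta$ lie in $(0,34QzM/N]$. So with $U=\lceil M/N\rceil$, only the indices $i=i_0+uN^2$ with $0\le i_0<N^2$ and $-1\le u\le U-2$ contribute.

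Consider the translation
\[ \mathsf T(J,a,n,p)=(J,\,a+Q^2n/J,\,n,\,p). \]
It does not change $a$ modulo $n$ or modulo any element of $\cD$, and it does not change $\Delta$ when $J/d=J'/d'$. Hence it permutes the vertices and preserves $A$. It adds $Q^2$ to the position, so $\mathsf T^u$ maps $\cW_{i_0}$ onto $\cW_{i_0+uN^2}$. Moreover, $\mathsf T^u\bv$ satisfies the condition $p\mid a$ exactly when $\bv$ has class $(p,u\bmod p)$. Therefore
\[ \mu_{i_0+uN^2}=\|X(u)A_{\cW_{i_0}}X(u)\|. \]
By Lemma \ref{lem:random}, we have $\mu_i\le18L^{21}$ for all but $N^2UQ^{-5}\ll xQ^{-5}$ of the contributing indices. Each exceptional index adds at most $z^2Q^4$ to \eqref{eq:blocks}, for a total of $O(x)$. From \eqref{eq:form} we conclude that
\[ S^{\ne}_\good-S^{\Maj}_\good\ll L^{21}zx=xKL^{-9}. \]
Together with Lemmas \ref{lem:reduce} and \ref{lem:major}, this proves the proposition.
\end{proof}

\section{Shifted primes with a very large prime factor}

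We now sieve the numbers $2kr+1$, where $k\in\cK$ and $r$ is a prime in $(H,2H]$, with $H=x/K$. Apart from Proposition \ref{prop:II}, we use the fundamental lemma of the sieve, the Siegel--Walfisz theorem, and the Bombieri--Vinogradov theorem in their standard forms (see \cite[Chapters 5, 6, and 17]{IK}).

Put $N_0=\lceil\exp(L^{4/5})\rceil$, and let $N_1$ be the largest number $2^iN_0$ not exceeding $x^{1/2}\exp(-2L^{9/10})$. Below, $N$ runs over the numbers $2^iN_0$ in $[N_0,N_1)$. Let $\rho_N$ be the indicator function of the integers $m$ with $P^-(m)>N$, and write $\rho=\rho_{N_0}$. Put
\[ V=\prod_{\ell\le N_0}\Big(1-\frac1\ell\Big),\qquad V_k=\prod_{\substack{\ell\le N_0\\\ell\nmid2k}}\Big(1-\frac1{\ell-1}\Big), \]
so that $1\le V_k/V\ll\log L$ for $k\in\cK$. Our numbers lie in $I_k=(2kH+1,4kH+1]\subset(2x,17x]$. We compare them with all the integers in that interval by means of
\[ \cR_k(F)=\sum_{H<r\le2H}F(2kr+1)\log r-\frac{V_k}{2kV}\sum_{v\in I_k}F(v). \]
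For an interval $I$, let $F_{n,I}$ be the indicator function of the integers $nm$ with $m\in I$ and $\rho(m)=1$.

\begin{lem}\label{lem:I}
For every fixed $A>0$, uniformly for $k\in\cK$, we have
\[ \sum_n\sup_I|\cR_k(F_{n,I})|\ll_AHL^{-A}, \]
where $n$ runs over $1$ and the primes in $(N_0,N_1]$.
\end{lem}

\begin{proof}
Let $\lambda$ be the length of the interval of real $t\in(H,2H]$ with $(2kt+1)/n\in I$. We apply the fundamental lemma to both sums in $\cR_k(F_{n,I})$, with level $\exp(L^{9/10})$. Its relative error is then smaller than any power of $1/L$.

No prime factor of $2k$ divides $2kr+1$. If $c$ is squarefree, $N_0$-friable, and prime to $2k$, then $nc\mid2kr+1$ places $r$ in one reduced class modulo $nc$. So the first sum has main term $V_k\lambda/\phi(n)$. Its remainders are errors in the prime number theorem to the moduli $nc$ with $c\le\exp(L^{9/10})$. These moduli are distinct and at most $x^{1/2}\exp(-L^{9/10})$, so by the Bombieri--Vinogradov theorem the remainders total $O_A(HL^{-A})$.

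In the second sum, $m$ runs over an interval of length $2k\lambda/n$. After multiplication by $V_k/(2kV)$, the main term is $V_k\lambda/n$ and the remainder is $O(\exp(L^{9/10}))$. The two main terms agree for $n=1$ and differ by $O(H/n^2)$ otherwise. Summing over $n$ completes the proof.
\end{proof}

\begin{lem}\label{lem:II}
Let $F_N(v)=\sum\rho_N(m)$, summed over the factorizations $v=mn$ with $n$ a prime in $(N,2N]$. Then $\sum_{k\in\cK}\cR_k(F_N)\ll xL^{-7/2}$.
\end{lem}

\begin{proof}
Let $M=x/N$; for $v\in I_k$, only $m\in(M,17M]$ occur. Divide this range into $\lceil z^3\rceil$ intervals $I$ of equal length. For $m\in I$, put
\[ \alpha_m=\rho_N(m)-\delta_I\rho(m), \]
where $\delta_I\in[0,1]$ is chosen so that $\sum_{m\in I}\alpha_m=0$.

We check \eqref{eq:SW}. Since $\alpha$ is supported on integers prime to $c$, it suffices to bound $\sum_{m\le t}\alpha_m\chi(m)$ for each character $\chi$ modulo $c$. For the principal character, at most one incomplete interval contributes, giving $O(M/z^3)$. For nonprincipal $\chi$ and $t\le17M$, we have
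\[ \sum_{m\le t}\rho_N(m)\chi(m)\ll_AML^{-A}, \]
and likewise with $\rho$ in place of $\rho_N$. To see this, write $m>1$ as $m_1\ell$ with $\ell=P(m)$. For each $m_1\le17M/N_0$, the prime $\ell$ runs over an interval below $17M/m_1$. Since $c\le(\log N_0)^{O(1)}$, the Siegel--Walfisz theorem bounds the sum over $\ell$ by $O_A(ML^{-A-1}/m_1)$. Taking $A$ large and summing over the intervals $I$ gives \eqref{eq:SW}.

With $g$ as in Proposition \ref{prop:II}, we have $F_N=g+\sum_{n\in\cN}\sum_I\delta_IF_{n,I}$ on $I_k$. The double sum contributes negligibly by Lemma \ref{lem:I}. Also $\sum_{v\in I_k}g(v)\ll x/z^2$ by \eqref{eq:SW}. Finally, Cauchy's inequality and Proposition \ref{prop:II} give
\[ \sum_{H<r\le2H}\log r\sum_{k\in\cK}g(2kr+1)\ll(HL)^{1/2}(xKL^{-8})^{1/2}=xL^{-7/2}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shifted}]
Take $x=y/17$ and $F=\rho-\sum_NF_N$. There are $O(L)$ values of $N$, so Lemmas \ref{lem:I} and \ref{lem:II} give $\sum_{k\in\cK}\cR_k(F)\ll xL^{-5/2}$. Since $\#\cK\gg K/\log L$, we can fix $k\in\cK$ with
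\begin{equation}\label{eq:goodk}
\cR_k(F)\ge-HL^{-2}.
\end{equation}

The values of $F$ are easy to describe. We have $F(v)=0$ if $P^-(v)\le N_0$, and $F(v)=1$ if $P^-(v)>N_1$. If $P^-(v)\in(N,2N]$, then $F(v)=1-\nu$, where $\nu\ge1$ counts the distinct prime factors of $v$ in $(N,2N]$. Now $\nu-1\le\binom\nu2$, and $\sum_{m\le t}\rho(m)\ll t/\log N_0$ for $t\ge N_0$. So the negative values of $F$ on $I_k$ have total size
\[ \ll\frac x{\log N_0}\sum_N\bigg(\sum_{N<p\le2N}\frac1p\bigg)^2\ll\frac x{\log^2N_0}\ll xL^{-8/5}. \]
The interval $I_k$ contains $(1+o(1))2kH/L$ primes, so $\sum_{v\in I_k}F(v)\ge(1+o(1))2kH/L$. By \eqref{eq:goodk},
\[ \sum_{H<r\le2H}F(2kr+1)\log r\ge(1+o(1))H/L. \]
Hence at least $(1+o(1))H/L^2$ primes $r\in(H,2H]$ satisfy $P^-(2kr+1)>N_1$.

If one of these numbers $2kr+1$ is composite, it is a product $nm$ of two primes with $N_1<n\le y^{1/2}$. For fixed $n$, the solutions have the form $r=r_0+nj$ and $m=m_0+2kj$, where $nm_0-2kr_0=1$ and $1\le j\ll H/n$. By Proposition \ref{prop:sieve}, there are $O(H(\log L)^2/(nL^2))$ of them. Since $\sum1/n\ll L^{-1/10}$ over these primes $n$, the composite values number $o(H/L^2)$.

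So $2kr+1$ is a prime not exceeding $y$ for $\gg H/L^2\gg y/(2k\log^2y)$ primes $r$. The multiplier satisfies $2k\le8K\le(\log y)^{C_0}$, and the theorem follows.
\end{proof}

\begin{thebibliography}{MP13}

\bibitem[An52]{An} N. C. Ankeny, \emph{The least quadratic non residue}, Ann. of Math. (2) \textbf{55} (1952), 65--72.

\bibitem[Ba90]{Ba} E. Bach, \emph{Explicit bounds for primality testing and related problems}, Math. Comp. \textbf{55} (1990), 355--380.

\bibitem[BH98]{BH} R. C. Baker and G. Harman, \emph{Shifted primes without large prime factors}, Acta Arith. \textbf{83} (1998), 331--361.

\bibitem[Er61]{Er} P. Erd\H{o}s, \emph{Remarks on number theory. I}, Mat. Lapok \textbf{12} (1961), 10--17.

\bibitem[GK91]{GK} S. W. Graham and G. Kolesnik, \emph{Van der Corput's method of exponential sums}, Cambridge University Press, 1991.

\bibitem[HR74]{HaRi} H. Halberstam and H.-E. Richert, \emph{Sieve methods}, Academic Press, 1974.

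\bibitem[Ha07]{Ha} G. Harman, \emph{Prime-detecting sieves}, Princeton University Press, 2007.

\bibitem[HR21]{HR} H. A. Helfgott and M. Radziwi\l\l, \emph{Expansion, divisibility and parity}, arXiv:2103.06853.

\bibitem[IK04]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, American Mathematical Society, 2004.

\bibitem[MP13]{MP} G. Martin and P. Pollack, \emph{The average least character nonresidue and further variations on a theme of Erd\H{o}s}, J. London Math. Soc. (2) \textbf{87} (2013), 22--42. We quote the version arXiv:1112.1175.

\bibitem[MR16]{MR} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. (2) \textbf{183} (2016), 1015--1056.

\bibitem[Mo94]{Mo} H. L. Montgomery, \emph{Ten lectures on the interface between analytic number theory and harmonic analysis}, American Mathematical Society, 1994.

\bibitem[OA26a]{OA1} OpenAI, \emph{The Poisson--Dirichlet law for prime predecessors}, preprint, September 2026, \texttt{github.com/openai/math}.

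\bibitem[OA26b]{OA2} OpenAI, \emph{Weighted dilation graphs, smooth shifted primes and totient fibers}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Pi23]{Pi} C. Pilatte, \emph{Improved bounds for the two-point logarithmic Chowla conjecture}, arXiv:2310.19357.

\bibitem[RV07]{RV} M. Rudelson and R. Vershynin, \emph{Sampling from large matrices: an approach through geometric functional analysis}, J. ACM \textbf{54} (2007), Art.~21.

\bibitem[Ta16]{Ta} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016), e8.

\bibitem[Tr08]{Tr08} J. A. Tropp, \emph{Norms of random submatrices and sparse approximation}, C. R. Math. Acad. Sci. Paris \textbf{346} (2008), 1271--1274.

\bibitem[Tr12]{Tr12} J. A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012), 389--434.

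\bibitem[Wa26]{Wa} M. N. Walsh, \emph{Shifted convolutions of divisor functions}, arXiv:2610.40439.

\end{thebibliography}

\end{document}
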